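\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathsf E}
\renewcommand{\P}{\mathsf P}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\med}{mid}

\title{Law of the natural length of the SLE$_{8/3}$ loop on a cylinder}
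\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the law of the natural length of the SLE$_{8/3}$ loop that winds around a flat cylinder. Its Laplace transform is given by a Painlev\'e III transcendent. Equivalently, we find the law of the tip of periodic SLE$_{8/3}$ at a fixed natural time. We also find the law of the length of a planar loop conditioned to meet its own translate. These are the scaling functions predicted for polymers by Fendley and Saleur and by Zamolodchikov. The proof rests on an integration by parts formula that relates one loop to two.
\end{abstract}

\section{Introduction}

The Schramm--Loewner evolution SLE$_\kappa$ \cite{Sch} is the proven or conjectured scaling limit of many lattice paths. It can be run with two clocks. Capacity is the clock of the Loewner equation. Natural length, the Minkowski content of dimension $1+\kappa/8$ \cite{LR}, is the continuum version of the number of steps. For self-avoiding walks and polygons, whose limit should be SLE$_{8/3}$ \cite{LSW04}, the classical question is asked in the second clock: how far does the path get in a given number of steps?

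For the first clock, Butkovsky, Margarint and Yuan \cite{BMY} characterised the law of the tip at a fixed time. They realised it as the stationary law of a planar diffusion and computed some of its moments. No such diffusion is available for natural length. It is known that the length has all moments \cite{RZ}, and even exponential moments \cite{Zexp}, but we know of no published derivation of its exact law for an SLE curve or loop.

A formula has been predicted since 1992. Starting from a supersymmetric description of polymers \cite{Sal} and the equations of Cecotti and Vafa \cite{CV}, Fendley and Saleur \cite{FS} argued that the scaling function of one self-avoiding loop around a cylinder is given by a solution of Painlev\'e III. Zamolodchikov \cite{Zam} proposed a companion formula for a contractible loop. Tracy and Widom \cite{TW} proved the analytic identities linking these functions to the thermodynamic Bethe ansatz. Their relation to random curves remained conjectural.

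In this article we prove both formulas for the SLE$_{8/3}$ loop measure of Werner \cite{Wer}. The results concern the continuum model at $\kappa=8/3$. We do not prove convergence of any lattice model.

The proof does not use supersymmetry. A figure eight is a limit both of single loops and of pairs of loops, so it produces a boundary term in an integration by parts for either. We show that the two boundary terms are proportional. As in \cite{BMY}, a change to logarithmic scale leads to an ergodic diffusion. Here it describes the four arms at the point of contact, and both terms are governed by the same eigenfunction. Two choices of vector field then give two quadratic relations between length distributions, which combine into Painlev\'e III.

Several ideas come from earlier work. Infinitesimal conformal invariance of loop measures is used in \cite{CP,BJ}. Differentiating a hard-core constraint, so that two objects merge into one, underlies the exact formulas for branched polymers in \cite{BI,KW}. The simultaneous growth of several arms is taken from \cite{Z2,HL,FWY}. Our second relation was suggested by the chiral ring relation in \cite{CV}.

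Section~\ref{s:main} states the results and Section~\ref{s:proofs} proves them.

\medskip
\noindent\textbf{Convention on constants.} The letters $C,c$ denote positive constants and $\eta$ an arbitrarily small positive number; all three may change between occurrences. Constants may depend on $\eta$, on the order of a moment and on fixed test functions, except that those appearing in exponents are absolute. We write $O(\rho^\infty)$ for a quantity that is $O(\rho^k)$ for every $k$, and $\mu[F;E]$ for $\int_EF\,d\mu$.

\section{Main results}\label{s:main}

Let $\mu$ be Werner's measure on simple loops, the image of the Brownian loop measure under taking the outer boundary \cite{Wer}. A conformal map between any two domains carries the restriction of $\mu$ to the first onto its restriction to the second. This measure is the SLE$_{8/3}$ loop measure of \cite{Zloop}. Almost every loop $\gamma$ has a Minkowski content measure $\mm$, the weak limit of $\eps^{-2/3}\ind\{\dist(z,\gamma)\le\eps\}\,d^2z$. It charges every arc, and a conformal map $f$ transforms it with the factor $|f'|^{4/3}$ \cite{LR,Zloop}.

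We identify the flat cylinder $\C/2\pi i\mathbb Z$ with $\C^*=\C\setminus\{0\}$ by the exponential map. The natural length on the cylinder is then
\[
L=\int dL,\qquad dL:=|z|^{-4/3}\,\mm(dz).
\]
Let $\mu_1$ be the restriction of $\mu$ to loops that surround $0$, and let $\mu_0=\mu-\mu_1$. For $F$ invariant under multiplication by $\C^*$, its integral per unit area of the cylinder is
\[
\mu_j^\#[F]:=\frac1{2\pi}\,\mu_j\bigl[F;\ 0\le\max_\gamma\log|z|<1\bigr].
\]
The measure $\mu_1^\#$ is finite. Normalised, it is the law $\P$ of the SLE$_{8/3}$ loop around the cylinder, modulo translations.

Let $u$ be the unique solution on $(0,\infty)$ of
\begin{equation}\label{P3}
u''+\frac{u'}x=\sinh u,\qquad u(x)=-\tfrac23\log x+O(1)\ \text{ as }x\to0,\qquad u(\infty)=0.
\end{equation}
This is a form of the third Painlev\'e equation \cite{MTW}.

\begin{theorem}\label{T1}
There is a constant $c_0>0$ such that for all $\lambda>0$
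\[
\E\,e^{-\lambda L}=-\tfrac32\,x\,u'(x),\qquad x=(c_0\lambda)^{3/4}.
\]
\end{theorem}

Next, consider planar loops per unit Euclidean area, and let $\mu_\times^\#$ be the resulting finite measure on loops with $\gamma\cap(\gamma+2\pi i)\neq\emptyset$. For these loops $L$ means $\mm(\C)$.

\begin{theorem}\label{T2}
With the same $x$,
\[
\frac{\mu_\times^\#[e^{-\lambda L}]}{\mu_\times^\#[1]}=\tfrac94\,x^2\bigl(u'(x)^2-2\cosh u(x)+2\bigr).
\]
\end{theorem}

The constant $c_0$ fixes the unit of length, and we do not compute it. The law of $L/\E L$ contains no unknown constant.

\begin{corollary}\label{Cor}
Put $g=\Gamma(1/3)/\Gamma(2/3)$. Then $\E L=9c_0/(4g^2)$, and
\[
\frac{\E L^2}{(\E L)^2}=\frac{g^6}{36}-\frac12=1.1654\ldots,\qquad
\lim_{\ell\to0}\ell^3\log\P(L\le\ell\,\E L)=-\frac{g^6}{108}.
\]
\end{corollary}

\begin{remark}
Root the loop uniformly in natural length and lift it to a planar path from $0$. Rotate this path uniformly and rescale it to length one. We obtain a path $\gamma\colon[0,1]\to\C$ in natural time whose periodic continuation is simple. It is the conjectural limit of a uniform $n$-step walk with self-avoiding periodic continuation. Its tip is isotropic and $|\gamma(1)|=2\pi L^{-3/4}$, so Theorem~\ref{T1} gives the law of this tip.
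\end{remark}

We now state the integration by parts formula behind both theorems. A \emph{configuration} $\omega$ is one loop, or an ordered pair $(\gamma,\gamma')$ of disjoint loops. Let $\M$ be the measure equal to $\mu$ on single loops and to $\mu\otimes\mu$ on disjoint pairs. Let $D=D(\omega)$ be the open set of points surrounded by exactly one loop. For $W$ holomorphic near $\omega$ put
\[
\mathcal D_WH:=\frac d{dt}\Big|_{t=0}H\bigl((\mathrm{id}+tW)\omega\bigr),\qquad \LL_W:=\tfrac12(\mathcal D_W-i\mathcal D_{iW}).
\]

Fix distinct points $p,p'$ of the sphere. Let $\mathcal C_1$ be the set of loops that do not separate them. Let $\mathcal C_2$ be the set of pairs in which $\gamma$ separates $p$ from $\gamma'$, and $\gamma'$ separates $p'$ from $\gamma$. Along a loop in $\mathcal C_1$ there is a continuous branch of
\[
V(z):=\log\frac{z-p}{z-p'}\qquad(V(z):=\log z\ \text{ if }p=0,\ p'=\infty).
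\]
We write $\av V:=L^{-1}\int V\,dL$ for the average along the loop.

A function $H_0$ of non-empty bounded open sets $D$ is \emph{regular} if it has three properties. It is bounded and Lipschitz for the sum of the Hausdorff distances between the sets and between their complements. It vanishes unless $\partial D$ lies in a fixed compact set $K_0\subset\C^*\setminus\{p,p'\}$. Finally, at almost every configuration, $\mathcal D_WH_0$ exists and is real-linear in $W$. The last property holds for smooth functions of the distances from fixed points to $\omega$, in any M\"obius coordinate, because the nearest points are a.e.\ unique by translation invariance.

\begin{lemma}\label{L:key}
There is $(a_1,a_2)\in\C^2\setminus\{0\}$ such that for all $p,p'$, all regular $H_0$ and all $\phi\in C_c^\infty(0,\infty)$, the function $H=\phi(L)H_0$ satisfies
\begin{equation}\label{key}
a_1\,\M\bigl[\LL_{z(V-\av V)}H-\av{zV'}H;\ \mathcal C_1\bigr]=a_2\,\M\bigl[\LL_{z\ind_\gamma}H;\ \mathcal C_2\bigr].
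\end{equation}
\end{lemma}

Here $L$ is the total length of the configuration. The field $z\ind_\gamma$ translates $\gamma$ along the cylinder and leaves $\gamma'$ in place. We shall see that neither $a_1$ nor $a_2$ vanishes.

\section{Proofs}\label{s:proofs}

\subsection{Resampling and arm estimates}

From now on SLE means SLE$_{8/3}$. We fix a smooth non-decreasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. We put $\alpha_n=(9n^2-1)/12$, so that
\[
\alpha_1=\tfrac23,\qquad\alpha_2=\tfrac{35}{12},\qquad\alpha_3=\tfrac{20}3.
\]
We use the following known facts.

\smallskip
(a) Chordal SLE is reversible \cite{Zrev}. Conditioned to stay in a simply connected subdomain that agrees with the domain near the endpoints, it is chordal SLE there \cite{LSW03}. An \emph{$n$-SLE} consists of $n$ independent chordal SLEs conditioned to be disjoint. It is the only law under which each curve, given the others, is a chordal SLE in their complement \cite{BPW}.

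(b) Root and orient a loop under $\mu(d\gamma)\,\mm(dz)$. After a positive stopping time, the rest of the loop is a chordal SLE back to the root \cite[Theorem 1.1]{Zloop}. If the loop is instead rooted at its farthest point from a given centre, then $\mu$ becomes a multiple of the area integral, over the root, of the SLE bubble measures in the corresponding discs. The bubble measure is the limit as $b\to a$ of $|a-b|^{-2}$ times the law of SLE from $a$ to $b$, and it has the same Markov property \cite{LW,LSW03}.

(c) For a disc $B$ let $M_\eps(B)=\eps^{-2/3}\operatorname{Area}\{z\in B:\dist(z,\gamma)\le\eps\}$, and let $M_0(B)=\mm(B)$. Integrating the multi-point estimate \cite[Theorem 1.1]{RZ} gives, for SLE from $a$ to $b$ in the unit disc and every integer $k\ge1$,
\begin{equation}\label{mom1}
\E\,M_\eps(B(0,s))^k\le C|a-b|^2s^{2/3+4k/3},\qquad0\le\eps\le s\le\tfrac14.
\end{equation}
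By (b) and a covering argument it follows that
\begin{equation}\label{mom}
\mu\bigl[M_\eps(B(z,s))^k;\ \diam\gamma\ge S\bigr]\le C(s/S)^{2/3}s^{4k/3},\qquad0\le\eps\le s\le S.
\end{equation}

(d) There is $\sigma>0$ with the following property. If one of the two boundary arcs between the endpoints of a chordal SLE avoids $B(0,d)$, then the curve meets $B(0,s)$ with probability at most $C(s/d)^{2\sigma}$. If the whole boundary avoids $B(0,\sqrt{sd})$, this follows from \eqref{mom1}. Otherwise it is the power bound for unforced crossings in \cite[Section 2 and proof of Theorem 1.10]{KS}.

(e) Let $\Omega_t=\{|z|>e^t\}\cup\{\infty\}$. A continuum of capacity $e^t$ containing $0$ has radius comparable to $e^t$. Its exterior is $f(\Omega_t)$, where $f$ is conformal and
\begin{equation}\label{koebe}
f(z)=z+a+O(e^{2t}/|z|),\quad|a|\le2e^t,\qquad f'(z)=1+O(e^{2t}/|z|^2)\ \text{ for }|z|\ge2e^t.
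\end{equation}
Let $\E_{t,\theta}$ refer to an $n$-SLE in $\Omega_t$ with endpoints $e^{t+i\theta_j}$, where $\theta_1<\dots<\theta_{2n}<\theta_1+2\pi$. Grow the curves from all $2n$ ends at equal capacity speeds, so that the hull has capacity $e^{t+h}$ at time $h$. Stop at the time $T$ when one curve is complete. For $h<T$, the unexplored parts are the image under $f$ of an $n$-SLE in $\Omega_{t+h}$ with angles $\theta(h)$. By \cite{FWY},
\begin{equation}\label{doob}
P_hv(\theta):=\E_{t,\theta}[v(\theta(h));\,T>h]=e^{-\alpha_nh}\,G(\theta)\,Q_h(v/G)(\theta).
\end{equation}
Here $G$ is $\prod_{j<k}\sin^{3/4}((\theta_k-\theta_j)/2)$ divided by the partition function of the $n$-SLE, and $Q_h$ is the semigroup of the reversible diffusion
\begin{equation}\label{dyson}
d\theta_j=\sqrt{\frac4{3n}}\,dB_j+\frac1n\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,dh.
\end{equation}
For some $h_0$, the density of $Q_{h_0}$ with respect to the invariant law $\varpi$ is bounded above and below \cite[Section 5]{HL}.

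\smallskip
Since $P_{h_0}1\le1$, fact (e) shows that $G$ is bounded and $1/G\in L^1(\varpi)$. It also gives, uniformly in $\theta$ and in large $h$,
\begin{equation}\label{green}
\P_{t,\theta}\bigl(\text{all $n$ curves reach }|z|=e^{t+h}\bigr)\asymp G(\theta)e^{-\alpha_nh}.
\end{equation}
Indeed, this event forces $T\ge h-\log4$. Conversely, with probability at least $cGe^{-\alpha_nh}$ we have $T>h$ and well separated angles $\theta(h)$. All the remaining curves then go far enough with probability at least $c$.

Let $E,E'$ be disjoint closed discs of the sphere, and consider configurations all of whose loops meet $E$. If a component of $\omega\setminus E$ meets $E'$, its subarc between the first and the last visit to $E'$ is called a \emph{bridge}. Mark $n$ bridges in all possible ways, that is, multiply $\M$ by counting measure. The \emph{remainder} $\K$ is the rest of $\omega$, together with the pairing of the endpoints.

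\begin{lemma}\label{L:gibbs}
Given $\K$, the marked bridges that lie in one component of the complement of $E\cup\K$ form a multiple SLE in that component.
\end{lemma}

\begin{proof}
By (a) it suffices to treat one bridge. Weight by the content of its loop in $E$, which does not depend on the bridge, and root the loop in $E$. Follow the loop until it completes its $j$th passage from $E$ to $E'$, and follow its reversal until the $j'$th passage. If these arcs do not overlap, then by (a) and (b) the arc joining their tips is a chordal SLE. It is a bridge exactly when it avoids $E$, and every bridge arises from exactly one pair $(j,j')$. Now require it to avoid $E$ and the other loop, if there is one, and use restriction.
\end{proof}

A \emph{strand} in a disc $B$ is a component of $\omega\cap B$ that is not a whole loop.

\begin{lemma}\label{L:cross}
Let $k$ be the number of strands in $B(0,N)$ that meet $\bar B(0,1)$. For every $b$, we have $\mu[b^k;k\ge1]<\infty$ if $N$ is large enough. For every $N>1$, $k$ has all moments.
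\end{lemma}

\begin{proof}
Let $\gamma$ be the outer boundary of a Brownian loop. Its $2k$ crossings cut the annulus $\{1<|z|<N\}$ into sectors. Each crossing has the exterior of $\gamma$ on one side, so a path in the filled loop cannot pass through it. Hence at least $k$ components of the intersection of the filled loop with the annulus contain a crossing. Each contains a point of the Brownian path on $\{|z|=\sqrt N\}$, and therefore a Brownian crossing of one of the two half-annuli. So one half-annulus is crossed outwards at least $k/4$ times. None of these passages makes a closed circuit in that half-annulus, since $\gamma$ meets $\bar B(0,1)$.

Decompose the Brownian loop at its successive hits of the two circles. The mass of loops with $j$ outward passages, none making a circuit, is at most $Cq^{j-1}$. Here $q$ bounds the probability that one passage makes no circuit, and $q\to0$ as $N\to\infty$. This proves the first claim. For the second, cover a middle circle by small discs.
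\end{proof}

Let $\osc V$ be the largest oscillation of a continuous branch of $V$ along an arc of $\gamma$. If $\gamma$ stays in a compact set avoiding $p,p'$, then $\osc V$ is at most one plus the sum of finitely many numbers $k$ as above. To see this, cut the arc into pieces of oscillation one and cover the compact set by small discs. Thus
\begin{equation}\label{osc}
\osc V\text{ has all moments on such loops of diameter at least $c$.}
\end{equation}

We say that an annulus $\{s<|z-\zeta|<S\}$ \emph{has $n$ strands} if at least $n$ strands in $B(\zeta,S)$ meet $\bar B(\zeta,s)$.

\begin{lemma}\label{L:arms}
Restrict $\M$ to configurations whose loops meet a fixed bounded set and have diameter at least $c$. Take a fixed number of disjoint annuli, with radii $s_j<S_j<c/4$, and numbers $n_j\le3$. The mass of the event that the $j$th annulus has $n_j$ strands for every $j$ is at most $C\prod_j(s_j/S_j)^{\alpha_{n_j}-\eta}$.
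\end{lemma}

\begin{proof}
Consider a $k$-SLE in a domain containing the unit disc. Let $p_n(s)$ be the probability that at least $n$ curves meet $\bar B(0,s)$. We first show that
\begin{equation}\label{quench}
p_n(s)\le b^ks^{\alpha_n-\eta}\qquad\text{for some }b=b(\eta).
\end{equation}

Let $I$ consist of a curve $\beta$ and all the curves on a chosen side of it. We claim that, given the curves outside $I$, some curve of $I$ meets $\bar B(0,s)$ with probability at most $b^{|I|}s^\sigma$. Let $d$ be the distance from $0$ to the curves of $I\setminus\{\beta\}$, capped at $1$. The set $I\setminus\{\beta\}$ is a disjoint union of sets of the same type. By induction, $d\le v$ has probability at most $b^{|I|-1}v^\sigma$. By (d), the probability in the claim is at most $C\,\E(1\wedge s/d)^{2\sigma}\le Cb^{|I|-1}s^\sigma$. This proves the claim for large $b$. Among $n+1$ disjoint curves, one has all the others on the same side. Therefore
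\begin{equation}\label{boot1}
p_{n+1}(s)\le2kb^ks^\sigma p_n(s).
\end{equation}

Next, condition on all but $n$ curves, and let $d$ be the distance from $0$ to the boundary of the remaining domain. For $s\le cd$, by \eqref{green} and Koebe's theorem, the probability that the $n$ curves all meet $B(0,s)$ is at most $C(s/d)^{\alpha_n}$ times the probability that they all meet $B(0,cd)$. On the latter event they are the $n$ curves closest to $0$. Summing over the choice of the curves gives
\begin{equation}\label{boot2}
p_n(s)\le C\,\E(1\wedge s/d_{n+1})^{\alpha_n},
\end{equation}
where $d_{n+1}$ is the $(n+1)$th smallest distance, capped at $1$. Together, \eqref{boot1} and \eqref{boot2} improve an exponent $a$ in \eqref{quench} to $\min(a+\sigma/2,\alpha_n-\eta)$, at the price of increasing $b$. Starting from $a=0$, we reach \eqref{quench} in finitely many steps.

Now choose an annulus, say the first, whose outer disc contains no other annulus. Let $E$ be the complement of this disc, and $E'$ the concentric disc of radius $S_1/N$. Mark all $k$ bridges. The event $\mathcal A$ concerning the other annuli is determined by the remainder. By Lemma~\ref{L:gibbs} and \eqref{quench}, our mass is at most $(Ns_1/S_1)^{\alpha_{n_1}-\eta}\M[b^k;\mathcal A]$. For large $N$, Lemma~\ref{L:cross} and H\"older's inequality give $\M[b^k;\mathcal A]\le C\M[\mathcal A]^{1-\eta}$. We conclude by induction.
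\end{proof}

Write $\hgt=\max_\omega\log|z|-\min_\omega\log|z|$ for the height on the cylinder.

\begin{lemma}\label{L:tails}
Fix $0<\ell_1<\ell_2$. As $\rho\to0$,
\[
\mu[\gamma\subset B(1,\rho),\,L\ge\ell_1]=O(\rho^\infty),\qquad
\mu_j^\#[\hgt\ge\log(1/\rho),\,L\le\ell_2]=O(\rho^\infty).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{mom} by summing over dyadic diameters. For the second, use (b) to view the loop as a bubble in the unit disc. Let $T_k$ be the time when the conformal radius from $0$ drops to $100^{-k}$. The event $T_1<\infty$ has finite mass. At time $T_k$, map the remaining domain to the disc, fixing $0$. If $T_{k+1}<\infty$, the image curve crosses $\{\frac14<|z|<\frac12\}$ before $T_{k+1}$. By Koebe's theorem, the content of this crossing is comparable to its contribution to $L$.

Let $q(\ell)$ be the supremum, over endpoints $a,b$, of the probability that SLE in the disc has such a crossing of content at most $\ell$. Then $q(\ell)\to0$ as $\ell\to0$. For small $|a-b|$ this follows from \eqref{mom1}. For the other endpoints, the curve is the image of one fixed SLE under a compact family of M\"obius maps, and $\mm$ charges every arc. Hence $\{T_k<\infty,\,L\le\ell_2\}$ has mass at most $C_\ell(2q(\ell))^k$, for every small $\ell$.
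\end{proof}

Let $m$ be the mean of $\theta_1,\dots,\theta_{2n}$, and put $e_k=k^2/(3n^2)$.

\begin{lemma}\label{L:spec}
Let $n=1$ and $0<b<4/3$, or $n=2$ and $0<b<1$. Assume that $b\neq e_k$ for all $k$, and let $0\le\eta<1/2$. Let $\Psi_t(\theta)$ be defined for $t$ in an interval with right endpoint $t_0\le0$. Suppose that $\Psi_t$ at $t=t_0$, and $\Psi_t-P_h\Psi_{t+h}$ for $0\le h\le h_0$, are bounded in absolute value by
\[
\mathcal R_t:=C_*G^{1-\eta}e^{(\alpha_n+b)t}.
\]
Then for $t\le t_0-h_0$
\[
\Psi_t=G\sum_{e_k<b}S_k\,e^{ikm}e^{(\alpha_n+e_k)t}+O(\mathcal R_t),\qquad|S_k|\le CC_*.
\]
Here $S_k$ is the value, or limit, of $e^{-(\alpha_n+e_k)t}\int e^{-ikm}(\Psi_t/G)\,d\varpi$ at the left end of the interval.
\end{lemma}

\begin{proof}
Under \eqref{dyson}, $m$ is a Brownian motion independent of the differences of the angles, and $Q_he^{ikm}=e^{-e_kh}e^{ikm}$. On the hyperplane $\sum\theta_j=0$ the derivative of the drift is at most $-\mathrm{Id}$. So the differences contract at rate $1$ under synchronous coupling, and their spectral gap is at least $1$. For $n=1$ the eigenfunctions are Gegenbauer polynomials in $\cos((\theta_2-\theta_1)/2)$, with eigenvalues $j(j+3)/3$, and the gap is $4/3$.

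Put $v_t=e^{-\alpha_nt}\Psi_t/G$. Since $G^{-\eta}\in L^2(\varpi)$, formula \eqref{doob} gives $\|v_t-Q_hv_{t+h}\|_2\le CC_*e^{bt}$. For $e_k<b$, sum these errors from the left end. The coefficient of $e^{ikm}$ in $v_t$ is then $S_ke^{e_kt}+O(C_*e^{bt})$. On the orthogonal complement of these modes, $Q_h$ decays at a rate larger than $b$. Iterating from $t_0$ bounds that component by $CC_*e^{bt}$. Finally apply $Q_{h_0}\colon L^2\to L^\infty$ and use the hypothesis once more.
\end{proof}

\subsection{Proof of Lemma~\ref{L:key}}

In Steps 1--3 we prove \eqref{key} for regular $H$ that vanish on sets of small diameter. Let $2\pi i\,\mathcal F_1[H]$ and $\mathcal F_2[H]$ be the two integrals in \eqref{key}.

\smallskip
\textbf{Step 1: boundary terms.} Put $U=(V-\av V)/(2\pi i)$ on $\mathcal C_1$, and $U=\ind_\gamma$ on $\mathcal C_2$. A pair $(z,z')$ of points of $\omega$ is a \emph{contact} if $\Re(U(z)-U(z'))\ge\frac12$. Let $\Delta$ be the least length $|z-z'|$ of a contact. We claim that for small $\delta$
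\begin{equation}\label{stokes}
\mathcal F_j[H\chi(\Delta/\delta)]=0,\qquad j=1,2.
\end{equation}
For $j=2$ this is the invariance of $\mu$ under multiplication.

For $j=1$, the function $V$ identifies the universal cover of the sphere minus $\{p,p'\}$ with $\C$. Consider Werner's measure on this cover. By conformal invariance, its restriction to loops that project injectively is $\mu|_{\mathcal C_1}$ times counting measure on branches. It is also locally invariant under the flows of complex multiples of the lifted fields $zV$ and $z$. Choose $\beta_0\in C_c^\infty(\mathbb R)$ with $\sum_k\beta_0(\cdot+2\pi k)=1$. Put $\tilde H=H\chi(\Delta/\delta)\beta_0(\Im\av V)$, extended by zero to loops that do not project injectively. As $\osc V$ is bounded when $\Delta\ge\delta$, this function lives on a set of finite mass in a bounded part of the cover. It is Lipschitz along the flows. Hence $\LL_{zV}\tilde H-\LL_z(\av V\tilde H)$ has integral zero. Since $\LL_z\av V=\av{zV'}$, summing over branches gives \eqref{stokes}.

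Let $(z,z')$ be a shortest contact, and put $\mathbf n=(z-z')/|z-z'|$. Ties are broken lexicographically in an independent uniformly rotated frame, over which we always average. If $\Delta$ is small, then $U(z)-U(z')=1+O(\Delta)$. On $\mathcal C_1$ this holds because the segment from $z$ to $z'$ meets the loop only at its ends, and so closes up a Jordan curve. Thus, almost everywhere,
\[
\LL_{zU}\Delta=\tfrac12\bar{\mathbf n}\,z+O\bigl(\Delta(1+\sup|U|)\bigr).
\]
By \eqref{stokes}, \eqref{osc} and dominated convergence,
\begin{equation}\label{flux}
\mathcal F_j[H]=-\lim_{\delta\to0}\frac1{2\delta}\,\M\bigl[H\chi'(\Delta/\delta)\,\bar{\mathbf n}\,z;\ \mathcal C_j\bigr].
\end{equation}

\smallskip
\textbf{Step 2: localisation.} There is $c_1>0$ such that the two points of a short contact lie on different strands in every disc of radius at most $c_1$ that contains them. By Lemma~\ref{L:arms} and a union bound over a $\delta$-grid, the event $\{\Delta\le2\delta,\,H\ne0\}$ has mass at most $C\delta^{11/12-\eta}$. So we must exhibit a cancellation of order $\delta^{1/12}$ in \eqref{flux}. Put
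\[
r=\delta^{1/8},\qquad R_0=\delta^{1/10},\qquad
\Xi_\zeta=\frac4{\pi r^2\delta}\,\chi'(\Delta/\delta)\,\bar{\mathbf n}\,\ind\{|z-\zeta|<r/2\}.
\]
Replacing the factor $z$ by $\zeta$ costs $O(r\delta^{-1/12-\eta})$. Hence
\begin{equation}\label{flux2}
\mathcal F_j[H]=-\frac12\int\zeta\,\M[H\,\Xi_\zeta;\ \mathcal C_j]\,d^2\zeta+o(1),
\end{equation}
where $\zeta$ ranges over a small fixed neighbourhood of $K_0$.

Fix $\zeta$, and take $E=\bar B(\zeta,r)$ and $E'=B(\zeta,2r)^c$. Among all configurations with $j$ loops, mark an ordered pair $(\beta_1,\beta_2)$ of bridges lying in the unbounded component of the complement of $E\cup\K$. For $j=2$ require $\beta_1\subset\gamma$ and $\beta_2\subset\gamma'$. Let $\nu_j$ be the resulting measure on remainders, restricted to $\K\subset B(\zeta,R_0)$. It is invariant under rotations about $\zeta$, and it does not involve $p$, $p'$ or $H$.

Uniformise the unbounded component by $\zeta+\Omega_t$, so that $\beta_1$ joins the angles $\theta_1,\theta_2$ and $\beta_2$ joins $\theta_3,\theta_4$. The remainder consists of two arcs $\ell_+$ and $\ell_-$, where $\ell_+$ is the one with an end at $\theta_2$. Let $J$ be the indicator that, in this component, $\beta_1$ separates $p$ from $\beta_2$ and $\beta_2$ separates $p'$ from $\beta_1$. If $J=1$, then $\omega\in\mathcal C_j$, and $U$ is larger on $\ell_+$ than on $\ell_-$ by $1+O(R_0)$. Define $\Xi(\K)$ like $\Xi_\zeta$, using the shortest pair in $\ell_+\times\ell_-$.

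We now replace $H\,\Xi_\zeta\ind_{\mathcal C_j}$ by the sum of $HJ\,\Xi(\K)$ over all markings. This sum has at most one non-zero term. Both expressions vanish unless there is a contact of length at most $2\delta$ at a point of $B(\zeta,r/2)$. Given such a contact, they agree except in two cases.

In the first case, $\{r<|z-\zeta|<R_0\}$ has three strands. There are then also two strands from radius $C\delta$ to $r/4$ around the contact, and two from radius $R_0$ to $c_1$ around $\zeta$. By Lemma~\ref{L:arms}, this case contributes at most
\[
C\delta^{-3}\,\delta^{\alpha_2-\eta}(r/R_0)^{\alpha_3-\alpha_2}=C\delta^{1/96-\eta}.
\]
In the second case, there is another contact of length at most $2\delta$ with a point outside $B(\zeta,r)$. Using disjoint annuli around the two contacts, this case contributes at most
\[
C\delta^{-3}\,\delta^{-2}(\delta/r)^{2\alpha_2-\eta}\le C\delta^{5/48-\eta}.
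\]
Therefore, by Lemma~\ref{L:gibbs}, uniformly in $\zeta$,
\begin{equation}\label{loc}
\M[H\,\Xi_\zeta;\ \mathcal C_j]=\int\Xi(\K)\,\E_\K[HJ]\,d\nu_j+o(1).
\end{equation}
Under $\E_\K$ the bridges form a $2$-SLE outside $E\cup\K$, with the same pairing for $j=1$ and $j=2$.

\smallskip
\textbf{Step 3: the surviving mode.} For a $2$-SLE $\beta$ in $\zeta+\Omega_t$, let $D_\beta$ be the set of points separated from $\infty$ by exactly one curve. Put $\Psi_t(\theta)=\E_{t,\theta}[H(D_\beta)J]$.

A map $f$ as in \eqref{koebe} moves points by $O(e^t)$. So passing from $\beta$ to the configuration that contains $f(\beta)$ changes $H$ by $O(e^t)$. It does not change $J$ when either value of $H$ is non-zero. Also, $J=1$ forces both curves to reach a fixed distance from $\zeta$. By \eqref{green}, both $\E_\K[HJ]-\Psi_t(\theta)$ and $\Psi_t-P_h\Psi_{t+h}$ are $O(Ge^{(\alpha_2+1)t})$. Lemma~\ref{L:spec} with $b=9/10$ gives
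\begin{equation}\label{modes}
\E_\K[HJ]=Ge^{\alpha_2t}\Bigl(\sum_{|k|\le3}S_k^\zeta\,e^{ikm}e^{k^2t/12}+O(R_0^{9/10})\Bigr).
\end{equation}
The coefficients $S_k^\zeta$ do not depend on $j$ or $\delta$.

By the lower bound in \eqref{green}, $Ge^{\alpha_2t}$ is at most a constant times the conditional probability that both bridges reach distance $c_1$. Lemma~\ref{L:arms} then gives
\[
\int|\Xi|\,Ge^{\alpha_2t}\,d\nu_j\le C\delta^{-1/12-\eta}.
\]
Since $9/100>1/12$, the error in \eqref{modes} contributes $o(1)$ to \eqref{loc}.

A rotation by $\alpha$ multiplies $\Xi$ by $e^{-i\alpha}$ and adds $\alpha$ to $m$. So only $k=1$ survives the integration against $\nu_j$. With \eqref{flux2} we obtain
\[
\mathcal F_j[H]=b_j(\delta)\int\zeta\,S_1^\zeta\,d^2\zeta+o(1),\qquad
b_j(\delta):=-\frac12\int\Xi\,G\,e^{im+3t}\,d\nu_j .
\]
The numbers $b_j(\delta)$ do not depend on $\zeta$, $H$, $p$ or $p'$. For each $\delta$ choose a unit vector giving a linear relation between $b_1(\delta)$ and $b_2(\delta)$. A subsequential limit gives a non-trivial linear relation between $\mathcal F_1$ and $\mathcal F_2$. This is \eqref{key}.

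\smallskip
\textbf{Step 4: including the length.} Let $g$ be smooth, compactly supported and equal to $|z|^{-4/3}$ near $K_0$. Put
\[
L_\eps=\eps^{-2/3}\int g(z)\,k\bigl(\dist(z,\partial D)/\eps\bigr)\,d^2z,
\]
where $k$ is the multiple of $1-\chi$ for which $L_\eps\to L$. For small $\eps$, the previous steps apply to $\phi(L_\eps)H_0$.

Let $W=zU$. Define $\tilde L_\eps$ in the same way on the cover for $\mathcal C_1$, and as the sum over the two loops for $\mathcal C_2$. The integrands for $\LL_WL_\eps$ and $\LL_W\tilde L_\eps$ differ only within distance $2\eps$ of both points of a contact. By Lemma~\ref{L:arms} and \eqref{osc}, the difference is $O(\eps^{-5/3+\alpha_2-\eta})$ in $L^1$.

Write $d$ for the distance from $z$ to the curve and $z_*$ for the nearest point. Expanding $W(z_*)$ about $z$ and integrating by parts, we get
\begin{align*}
\LL_W\tilde L_\eps&=-\eps^{-2/3}\int gW(z_*)\,\partial_z[k(d/\eps)]\,d^2z\\
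&=\eps^{-2/3}\int\Bigl(\partial_z(gW)\,k(d/\eps)+\tfrac12gW'\,\tfrac d\eps\,k'(d/\eps)\Bigr)d^2z+o(1)\\
&\to\int\bigl(W\partial_zg+\tfrac23W'g\bigr)\,d\mm=\LL_WL.
\end{align*}
By \eqref{mom} and \eqref{osc}, all terms are uniformly integrable, and loops of small diameter contribute uniformly little. So \eqref{key} passes to the limit. \qed

\smallskip
For later use, note that $\LL_{zV}L=\frac23\int zV'\,dL$ and $\LL_{z\ind_\gamma}L=0$.

\subsection{Expansion at a point of the loop}

We shall mark points of a loop by short needles that cross it. Let $dy=d^2y/|y|^2$ be the area of the cylinder. Define $\M^\#$ in the same way as $\mu_j^\#$. For $F$ jointly invariant under multiplication we have
\begin{equation}\label{mt}
\M^\#\Bigl[\int F(\omega,y)\,dy\Bigr]=\M[F(\omega,1)].
\end{equation}

Let $\xi_y(z)=(z-y)/(z+y)$. Let $d_y$ be the signed distance to $\xi_y(\omega)$, positive on $\xi_y(D)$. The \emph{needle} $(y,\tau)$ has endpoints $p=\xi_y^{-1}(\tau)$ and $q=\xi_y^{-1}(-\tau)$, and weight
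\[
w_y^\tau=\chi\bigl(8d_y(\tau)/|\tau|\bigr)\,\chi\bigl(-8d_y(-\tau)/|\tau|\bigr).
\]
The weight vanishes unless $p\in D$ and $q\notin D$. Choose a smooth real function $A_0$ supported in $[1,2]$ such that $A(\tau)=\eps^{-8/3}A_0(|\tau|/\eps)$ satisfies
\begin{equation}\label{A}
\int A(\tau)\,d^2\tau=0,\qquad\int A(\tau)|\tau|^{2/3}\,d^2\tau=1.
\end{equation}
Put $w_y=\int A(\tau)w_y^\tau\,d^2\tau$. This is unchanged if the two sides of $\omega$ are swapped.

For a single loop, with distances measured on the cylinder, $|w_y|$ is at most
\[
\bar w_y:=C\eps^{-2/3}\ind\{\dist(y,\gamma)\le C\eps,\ \diam\gamma\ge c\eps\}.
\]
By M\"obius invariance, $\mu[w_y^\tau+w_y^{-\tau}]$ does not depend on $\tau$, so $\mu[w_y]=0$. Together with \eqref{mom} and \eqref{mt}, this gives for $S\le1$
\begin{equation}\label{small}
\bigl|\mu[w_y;\diam\le S]\bigr|\le\mu[\bar w_y;\diam>S]\le CS^{-2/3},\qquad
\mu[\bar w_yL;\diam\le S]\le CS^{2/3}.
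\end{equation}
Define the length-biased laws
\[
\Lambda_j(d\ell)=\mu_j^\#[L;\ L\in d\ell],\qquad j=0,1.
\]

In the rest of this subsection we work in the coordinate $\xi=\xi_1$. The ends of the cylinder are then at $\pm1$. Take $E=\{|\xi|\le s\}$ and $E'=\{|\xi|\ge2s\}$. Consider configurations whose loops meet $E$ and have diameter at least $cs$. The \emph{main bridge} is the one that reaches farthest; we orient it at random. If $0\notin D$, let $\varsigma=\pm1$ according as $D$ lies on its left or on its right. If $0\in D$, let $\varsigma=0$. When the remainder $\K$ is small, $\varsigma$ is determined by the position of $\pm1$ relative to the bridge.

An \emph{observable at scale $s$} is a function $Z(\K,\varsigma)$, taken to be zero if there is no bridge. Let $\nu$ be the measure on remainders obtained by marking any one bridge in the unbounded component. By Lemma~\ref{L:cross} it is finite. Write $\|Z\|_k$ for the norm of $\max_\varsigma|Z|$ in $L^k(\nu)$.

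\begin{lemma}\label{L:ope}
Let $\phi\in C_c^\infty(0,\infty)$.
\begin{enumerate}
\item[(i)] There is $k$ such that for every observable $Z$ at scale $s$,
\[
\M[Z\phi(L);\ 0\notin D]=c(Z)\,\Lambda_0[\phi]+O\bigl(\|Z\|_k\,s^{3/2}\bigr),
\]
where the number $c(Z)$ does not depend on $\phi$.
\item[(ii)] There is $c_*>0$ such that $\mu_j[w_1\phi(L)]\to c_*\Lambda_j[\phi]$ as $\eps\to0$, for $j=0,1$.
\item[(iii)] Let $Z^\tau$ be observables at scale $4|\tau|$, with $\|Z^\tau\|_k\le C/|\tau|$ for every $k$, such that
\begin{equation}\label{odd}
Z^{-\tau}(\K,-\varsigma)=-Z^\tau(\K,\varsigma),\qquad Z^{l\tau}(l\K,\varsigma)=l^{-1}Z^\tau(\K,\varsigma)\quad(l>0).
\end{equation}
Let $\rho$ be a sufficiently small fixed power of $\eps$. Let $Y=\int\psi(y)w_y\,dy$, where $\psi$ vanishes within distance $\rho$ of $\xi=0,\pm1$ and has $C^3$ norm at most $\rho^{-5}$ on the cylinder. Then
\[
\int A(\tau)\,\M[Z^\tau\phi(L)Y;\ 0\notin D]\,d^2\tau\to0\qquad\text{as }\eps\to0.
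\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: stability.} Let $X$ be the average of
\[
\chi\bigl(\dist(\omega,\{\pm1\})/2\rho\bigr)\,\chi\bigl(\max_\omega|\xi|/2\rho\bigr)
\]
over translations of $\omega$ in the $\xi$-plane, with a smooth even kernel supported in $B(0,\rho)$. By Lemma~\ref{L:tails}, the event $\{X\neq1,\ \phi(L)\ne0\}$ has mass $O(\rho^\infty)$. As $\rho$ will be a power of $s$, we may insert the factor $X$. We therefore study
\[
F=g(\varsigma)\,X\,\phi(L)\,Y,
\]
where $g$ is arbitrary, and $Y=1$ or $Y$ is as in (iii). In the second case we take $g(\varsigma)=\varsigma$ and consider only scales $e^t\ge\eps$.

For an oriented curve $\beta$ in $\Omega_t$, define $F_t(\beta)$ by the same formula, counting in $L$ only the part in $\{|\xi|\ge2e^t\}$. Suppose that our curve or configuration equals $f(\beta)$ outside a hull of capacity $e^t\le\rho^C$, with $f$ as in \eqref{koebe}. We claim that
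\begin{equation}\label{taylor}
F=F_t(\beta)+aF_t'(\beta)+\bar aF_t''(\beta)+\mathcal E,\qquad\|\mathcal E\|_k\le C\rho^{-C}e^{4t/3}\quad\text{for all }k.
\end{equation}
We check the factors in turn.

The value of $\varsigma$ is unchanged where $X\ne0$. The function $X$ is smooth under translations, and $f(\xi)=\xi+a+O(e^{2t}/\rho)$ on the part of the curve that affects it.

We have $dL=|2/(1-\xi^2)|^{4/3}\mm(d\xi)$. The map $f$ multiplies this measure by a factor $1+\Re(a\,k_0(\xi))+O(\rho^{-C}e^{2t}(1+|\xi|^{-2}))$, with $k_0$ smooth away from $\pm1$. Sum \eqref{mom1} or \eqref{mom} over dyadic annuli. Both the error term and the length counted in $\{|\xi|\le Ce^t\}$ are then $O(\rho^{-C}e^{4t/3})$ in every $L^k$.

Near $y\in\operatorname{supp}\psi$, in the coordinates $\xi_y$ and $\xi_{f(y)}$, the map $f$ is $\xi\mapsto l(y)\xi+O(\rho^{-C}e^t|\xi|^2)$. Hence
\[
w_{f(y)}^{l(y)\tau}(f(\beta))=w_y^\tau(\beta)+O(\rho^{-C}e^t\eps),
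\]
and both weights vanish unless $y$ is within $C\eps$ of $\beta$. A change of variables in $(y,\tau)$ moves the remaining dependence on $f$ into the smooth function $\psi(y)A(\tau)$, which we expand in $a$.

This proves \eqref{taylor}. The functionals $F'$ and $F''$ are finite sums of products of factors of the same types, with the same $g(\varsigma)$. The same computation, stopped at order zero, shows that $f$ changes each of $F,F',F''$ by $O(\rho^{-C}e^t)$ in every $L^k$.

\smallskip
\textbf{Step 2: the expansion.} Put $\Psi_t[F](\theta)=\E_{t,\theta}F_t(\beta)$, with $n=1$. All the terms above vanish unless the curve reaches $|\xi|=\rho/2$. By \eqref{green}, this has probability at most $CG(e^t/\rho)^{2/3}$. By H\"older's inequality, Lemma~\ref{L:spec} applies to $F$, $F'$ and $F''$ with any $b\in(\frac13,1)$ and with $C_*=C\rho^{-C}$. The modes that appear are $k=0,\pm1$.

Suppose $g(\varsigma)=\varsigma$. Reversing $\beta$ changes the sign of $F$, $F'$ and $F''$, so $S_0=0$ for all three. Hence $\Psi_t[F']$ and $\Psi_t[F'']$ are $O(\rho^{-C}G^{1-\eta}e^t)$. Since $P_hG^{1-\eta}\le G^{1-\eta}$ by Jensen's inequality, the first-order terms in \eqref{taylor} contribute only $O(\rho^{-C}G^{1-\eta}e^{2t})$. So in this case Lemma~\ref{L:spec} applies to $F$ with any $b\in(\frac13,\frac43)$.

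Let $R$ be the radius of $\K$. By \eqref{green}, the marked bridge reaches $CR$ with conditional probability at least $cG$. If $R\gg s$, there are then two strands between the radii $s$ and $R/2$. Lemma~\ref{L:arms} and scaling give
\begin{equation}\label{Rtail}
\int_{S\le R\le2S}G\,d\nu\le C(s/S)^{\alpha_2-\eta}.
\end{equation}
Here a second loop that is too small to give a strand is first integrated out; its total mass is bounded. In the same way, the remainder of the main bridge has radius at least $S$ only on a set of mass $C(s/S)^{\alpha_2-\eta}$.

Now apply Lemma~\ref{L:gibbs}, then \eqref{taylor}, and then the expansion of $\Psi_t$. Sum the errors over dyadic values of $R\le\rho^C$, using \eqref{Rtail} and H\"older's inequality. Since $\alpha_2>2$, the sum is dominated by $R\asymp s$, and the range $R>\rho^C$ is negligible. For $Z=Z(\K)$ and a large $k'$ we obtain
\begin{equation}\label{ope}
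\M[ZF]=\sum_{|k|\le1}c_k(Z)S_k[F]+O\bigl(\|Z\|_{k'}\,\rho^{-C}s^{5/3-\eta}\bigr),\qquad
c_k(Z):=\int Z\,G\,e^{ikm}e^{(2+k^2)t/3}\,d\nu.
\end{equation}
If $g(\varsigma)=\varsigma$, then $S_0[F]=0$ and the exponent $5/3$ improves to $2$.

\smallskip
\textbf{Step 3: the three claims.} Let $Y=1$. Then $F$ is invariant under $\xi\mapsto-\xi$, so $S_{\pm1}[F]=0$. By reversal, $S_0$ takes the same value for $g=\ind_{\varsigma=1}$ and $g=\ind_{\varsigma=-1}$.

To identify $S_0$, take $Z=s^{-2}\mm(E)$ on single loops. By scaling, $c_0(Z)$ is a positive number independent of $s$, and $\|Z\|_k\le Cs^{-4/3}$. By \eqref{mt}, $\mu_j[Z\phi(L)]$ is a constant times $(1+O(s^2))\Lambda_j[\phi]$. Letting $s$ be arbitrarily high powers of $\rho$ in \eqref{ope}, we find, with one constant $c>0$,
\[
S_0[\ind_{\varsigma\ne0}X\phi]=c\,\Lambda_0[\phi]+O(\rho^\infty),\qquad
S_0[\ind_{\varsigma=0}X\phi]=c\,\Lambda_1[\phi]+O(\rho^\infty).
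\]
Claim (i) now follows from \eqref{ope}, with $\rho$ a small power of $s$.

For (ii), take $Z=w_1^\tau+w_1^{-\tau}$ on single loops, at scale $4|\tau|$. It does not depend on $\varsigma$, and $c_0(Z)$ is a positive multiple of $|\tau|^{2/3}$. Integrate against $A$ and use \eqref{A}.

For (iii), condition \eqref{odd} gives $Z^\tau+Z^{-\tau}=\varsigma\tilde Z^\tau(\K)$ on $\{0\notin D\}$. It also shows that $c_{\pm1}(\tilde Z^\tau)$ depends only on $\arg\tau$. Since $A$ is radial with integral zero, the main terms in \eqref{ope} cancel. The error is $O(\eps^{-2/3}\eps^{-1}\rho^{-C}\eps^{2-\eta})$, which tends to zero.
\end{proof}

\subsection{Proofs of Theorems~\ref{T1} and~\ref{T2}}

Lifting by the logarithm identifies $\mu_0^\#$ with the measure, per unit area, of planar loops that avoid all their translates by non-zero multiples of $2\pi i$. By the chord theorem for plane continua \cite{Hopf}, these are exactly the loops not counted by $\mu_\times^\#$. Scaling and \eqref{mom} therefore give a constant $b\in(0,\infty)$ such that
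\begin{equation}\label{plane}
(\mu_0^\#+\mu_\times^\#)[L\in d\ell]=\frac b{2\sqrt\pi}\,\ell^{-5/2}\,d\ell .
\end{equation}
Put
\[
\Phi(\lambda)=\mu_1^\#[e^{-\lambda L}],\qquad N(\lambda)=\mu_\times^\#[e^{-\lambda L}].
\]
We prove two relations between these functions. The first comes from dilating the cylinder.

\begin{lemma}\label{L:one}
Both $a_1$ and $a_2$ are non-zero. There is $a>0$ such that
\begin{equation}\label{rel1}
N-\tfrac23\lambda N'=a\,\Phi^2.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:key} with $p=0$, $p'=\infty$ and
\[
H_0=\bigl(1-\chi(\hgt-M)\bigr)\,\chi'\bigl(\max_\omega\log|z|\bigr).
\]
Here $zV'=1$, so $\LL_{z(V-\av V)}L=\frac23L$. On the left of \eqref{key}, differentiating the second factor of $H_0$ gives $\chi''(\max\log|z|)$ times an invariant function, which integrates to zero. Differentiating the first factor gives $O(1/M)$, because planar loops of diameter at least $S$ have mass $CS^{-2}$ per unit area. On the right, the integrand is $\frac12\phi(L)\chi'(\hgt-M)\chi'(\max\log|z|)$, and the constraint of disjointness disappears as $M\to\infty$. In the limit,
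\[
a_1\,\mu_0^\#\bigl[\tfrac23L\phi'(L)-\phi(L)\bigr]=\pi a_2\,(\mu_1^\#\otimes\mu_1^\#)\bigl[\phi(L(\gamma)+L(\gamma'))\bigr].
\]
The function $\frac23\ell\phi'-\phi$ has integral zero against \eqref{plane}. So we may replace $\mu_0^\#$ by $-\mu_\times^\#$. All measures are now finite, and dominated convergence allows $\phi(\ell)=e^{-\lambda\ell}$. This gives $a_1(N-\frac23\lambda N')=\pi a_2\Phi^2$. Both $N-\frac23\lambda N'$ and $\Phi$ are positive, and $(a_1,a_2)\ne0$.
\end{proof}

The second relation comes from translating the arc between two marked points.

\begin{lemma}\label{L:two}
We have
\begin{equation}\label{rel2}
\bigl(b\sqrt\lambda-N'\bigr)^2-(\Phi')^2=b^2\lambda .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: an exact identity.} Let $r$ be a small fixed power of $\eps$, and put
\[
\psi(t)=\frac{\chi(|t-1|/r)\,\chi(|t|/r)\,\chi(1/(r|t|))}{\bar t-1}.
\]
Since $1/(\bar t-1)$ is antiholomorphic, $t\partial_t\psi=\psi_1+\psi_2$, where $\psi_1=O(r^{-2})$ is supported in $\{r\le|t-1|\le2r\}$, and $\psi_2=O(1)$ is supported where $|t|\asymp r^{\pm1}$. By Stokes' formula, their integrals over the cylinder are $\pi$ and $-\pi$.

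Take two needles $(y,\tau)$ and $(y',\tau')$, with endpoints $p,q$ and $p',q'$ and with weights $w$ and $w'$. Let $\phi\in C_c^\infty(0,\infty)$, and put
\[
H=\psi(y/y')\,w\,w'\,\phi(L)\,\ind_{0\notin D}.
\]
Apply Lemma~\ref{L:key} to the pairs $(p,p')$ and $(q,q')$, and subtract. To do so, insert the factor $1-\chi(\hgt-M)$, and then remove it by \eqref{osc} and dominated convergence. Up to a constant, the difference of the two logarithms is
\[
V=V_y-V_{y'},\qquad V_y=\log\frac{\xi_y-\tau}{\xi_y+\tau},\qquad V_{y'}=\log\frac{\xi_{y'}-\tau'}{\xi_{y'}+\tau'}.
\]
Along the loop, $V$ is nearly constant away from the needles and changes by $\pm2\pi i$ at each of them.

Write $[\,\cdot\,]_j$ for the integral against $A(\tau)A(\tau')\,d^2\tau\,d^2\tau'\,dy\,dy'$ and against $\M^\#$, over configurations with $j$ loops and $0\notin D$. By \eqref{mt}, we may instead fix $y=1$ or $y'=1$ and integrate against $\M$.

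By joint invariance, the one-loop integrand is $\LL_{zV}H+(y\partial_y+y'\partial_{y'})(\av VH)$. We replace $\av V$ by local averages. Let $\Theta=(4-|\xi_y/\tau|^2)^{-1}$ on $\{|\xi_y|<2|\tau|\}$, and $\Theta=\infty$ elsewhere. Put
\[
\med_y(g)=\tfrac i2\Bigl(\max_\gamma(\Im g-\Theta)+\min_\gamma(\Im g+\Theta)\Bigr).
\]
Let $V_y^\circ$ be the principal branch of $V_y$ off the needle, and set
\[
v=\med_y(V+V_{y'}^\circ)-V_{y'}^\circ(y),\qquad v'=\med_{y'}(V-V_y^\circ)+V_y^\circ(y').
\]
For a fixed loop, $(v-\av V)H$ and $(v'-\av V)H$ are single-valued, Lipschitz and compactly supported in $(y,y')$. Their derivatives therefore integrate to zero. So we may use the integrand $\LL_{zV}H+y\partial_y(vH)+y'\partial_{y'}(v'H)$.

On the two-loop side we obtain $[I\,\LL_{z\ind_\gamma}H]_2$. Here $I=0$ unless $\gamma$ alone separates $p$ from $q$ and $\gamma'$ alone separates $p'$ from $q'$. In that case $I=-1$ if the region between the two loops is contained in $D$, and $I=1$ otherwise. Use $\LL_{z\ind_\gamma}w=-y\partial_yw-\LL_{z\ind_{\gamma'}}w$ and integrate by parts in $y$; note that $I$ is locally constant on the support of $ww'$. With
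\[
Z=\LL_{zV}w+y\partial_y(vw),\qquad Z'=\LL_{zV}w'+y'\partial_{y'}(v'w'),
\]
we arrive at
\begin{multline}\label{exact}
a_1\bigl[\psi\phi\,(Zw'+wZ')+\psi ww'\phi'\,\LL_{zV}L+(v-v')(\psi_1+\psi_2)ww'\phi\bigr]_1\\
=a_2\bigl[I\psi\phi\,(w\,\LL_{z\ind_\gamma}w'-w'\LL_{z\ind_{\gamma'}}w)+I(\psi_1+\psi_2)ww'\phi\bigr]_2 .
\end{multline}

We now let $\eps\to0$. By \eqref{osc} and scaling, $\osc V_y$ has moments bounded uniformly in $\eps$ on $\{w\ne0\}$. Hence powers of $\osc V_y$ and $\osc V_{y'}$ cost only $\eps^{-\eta}$ in H\"older's inequality.

\smallskip
\textbf{Step 2: the terms containing $\psi$ tend to zero.} On the loop,
\[
|zV_y'|\le C\eps\,(\eps+|\xi_y|\wedge1)^{-2}.
\]
By \eqref{mom}, the term containing $\LL_{zV}L$ is $O(\eps^{1/3-\eta}r^{-C})$.

For the term containing $Z$, fix $y=1$ and take the main bridge at scale $4|\tau|$. At a point where the maximum or minimum in $\med_y$ is attained, $\Theta\le1+\osc V$ up to a constant. Hence $|Z|\le C\eps^{-1}(1+\osc V)^2$. The event that $\K$ has radius at least $r/10$ requires two strands, so it contributes $O(\eps^{-5/3+\alpha_2-\eta}r^{-C})$.

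Off this event, $V+V_{y'}^\circ$ is a branch of $V_1$ that is continuous along the arc $\K$. Near the needle, the derivative of $V_{y'}^\circ$ is $O(\eps r^{-2})$, and $z\partial_z=\frac12(1-\xi^2)\partial_\xi$. Therefore
\[
Z=Z^\tau+O\bigl(\eps r^{-2}(1+\osc V)^2\bigr),\qquad
Z^\tau:=\tfrac12\bigl(\LL_{V_1\partial_\xi}\,w-\LL_{\partial_\xi}(\med_1(V_1)\,w)\bigr).
\]
The error contributes $O(\eps^{1/3-\eta}r^{-C})$. In the definition of $Z^\tau$ we continue $V_1$ along $\K$, and the choice of branch does not matter. So $Z^\tau$ is an observable, and it does not depend on the second needle. Replacing $(\tau,\varsigma)$ by $(-\tau,-\varsigma)$ preserves $w$ and changes the signs of $V_1$ and $\med_1(V_1)$. Thus \eqref{odd} holds, and Lemma~\ref{L:ope}(iii) with $\rho=r^2$ shows that the term tends to zero.

Next consider the term containing $I\,\LL_{z\ind_{\gamma'}}w$, again with $y=1$. It vanishes unless both loops meet $\{|\xi|\le4|\tau|\}$. Off the same exceptional event, $\gamma$ is part of $\K$ and the main bridge lies on $\gamma'$. The condition at the second needle in the definition of $I$ is then automatic when $w'\ne0$. Up to $O(\eps)$, the factor equals the observable $\frac12I\,\LL_{\ind_{\gamma'}\partial_\xi}w$. This also satisfies \eqref{odd}, because $I$ changes sign with $\varsigma$. So this term tends to zero as well. The two terms at $y'$ are treated in the same way.

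\smallskip
\textbf{Step 3: the terms containing $\psi_1$.} We show that each equals $c_\eps\Lambda_0[\phi]+o(1)$, with a number $c_\eps$ that does not depend on $\phi$. In \eqref{mt}, average the fixed point $y$ over $B(1,r)$. The one-loop term then takes the form $\M[W\phi(L);0\notin D]$, where $W$ is an observable at scale $10r$. Indeed, $v-v'$ is found by continuing $V$ along $\K$. By \eqref{mom},
\begin{equation}\label{W}
\|W\|_k\le C\eps^{-\eta}r^{-4}(r^{4/3})^2=C\eps^{-\eta}r^{-4/3}.
\end{equation}
The same holds for the part of the two-loop term in which both diameters exceed $r/10$. The part in which neither does is negligible by Lemma~\ref{L:tails}.

Suppose that only one loop, say $\gamma$, has diameter at most $r/10$. By \eqref{small} and Lemma~\ref{L:tails}, replacing $\phi(L)$ by $\phi(L(\gamma'))$ costs $O(r^{2/3})$. Now integrate over $\gamma$ and $\tau$, with $\gamma'$ fixed, and let $d=\dist(y,\gamma')$. If $d\ge C\eps$, loops of diameter at most $cd$ do not interact with $\gamma'$, and $I$ has the same sign for all of them. So \eqref{small} bounds the result by $C(\eps+d)^{-2/3}$. The integral of this bound over $y\in B(1,Cr)$ is at most $C\sum_SM_S(B(1,Cr))$, where $S$ runs over the dyadic numbers between $\eps$ and $Cr$. By \eqref{mom}, we again obtain an observable of $\gamma'$ that satisfies \eqref{W}.

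Lemma~\ref{L:ope}(i) now gives the claim, with error $O(\eps^{-\eta}r^{1/6})$.

\smallskip
\textbf{Step 4: the terms containing $\psi_2$.} The needles are now at vertical distance $\log(1/r)+O(1)$. By Lemma~\ref{L:tails}, loops of height at least $\frac13\log(1/r)$ can be discarded or added freely. This removes the one-loop term.

In the two-loop term, the remaining loops are automatically disjoint, and each weight depends on its own loop only. The condition $0\notin D$ leaves two cases. Either neither loop surrounds $0$, and $I=1$; or both do, and $I=-1$. Put $\Lambda_j^\eps(d\ell)=\mu_j[w_1;L\in d\ell]$. The term equals
\[
-\pi\,(\Lambda_0^\eps\otimes\Lambda_0^\eps-\Lambda_1^\eps\otimes\Lambda_1^\eps)[\phi(\ell+\ell')]+o(1).
\]
Let $\tilde\phi(\ell,\ell')=\phi(\ell+\ell')-\phi(\ell)-\phi(\ell')$, so that $|\tilde\phi|\le C(1\wedge\ell)(1\wedge\ell')$. Then
\[
(\Lambda_0^\eps\otimes\Lambda_0^\eps)[\phi(\ell+\ell')]=(\Lambda_0^\eps\otimes\Lambda_0^\eps)[\tilde\phi]+2\Lambda_0^\eps[1]\,\Lambda_0^\eps[\phi],
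\]
and $\Lambda_0^\eps[1]=O(1)$ by \eqref{small}.

The measures $(1\wedge\ell)|\Lambda_0^\eps|$ and $|\Lambda_1^\eps|$ are bounded and tight in $(0,\infty)$. Indeed, small loops are controlled by \eqref{small}. On the other loops, which have finite $\mu_j^\#$-mass, $\int\bar w_y\,dy$ is bounded in $L^2$. This follows from \eqref{mom}, which also shows that the height has an exponential tail. So Lemma~\ref{L:ope}(ii) allows us to pass to the limit in the product measures.

\smallskip
\textbf{Step 5: conclusion.} Insert Steps 2--4 into \eqref{exact} and use $a_2c_*\ne0$. There are numbers $c_\eps$, independent of $\phi$, such that
\[
(\Lambda_0\otimes\Lambda_0)[\tilde\phi]-(\Lambda_1*\Lambda_1)[\phi]=c_\eps\Lambda_0[\phi]+o(1).
\]
Hence $c_\eps$ has a limit $c'$. Let $\Pi$ be the tempered distribution $\Pi[\phi]=\Lambda_0[\phi-\phi(0)]$. We have shown that $\Pi*\Pi-\Lambda_1*\Lambda_1-c'\Pi$ is supported at $0$. Its Laplace transform is therefore a polynomial.

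By \eqref{mom}, $N'(0)$ and $\Phi'(0)$ are finite. By \eqref{plane}, the transform of $\Pi$ is a constant minus $b\sqrt\lambda-N'$. The transform of $\Lambda_1$ is $-\Phi'$. So for some number $c''$ the function
\[
(b\sqrt\lambda-N')^2-(\Phi')^2+c''(b\sqrt\lambda-N')
\]
is a polynomial. As $\lambda\to\infty$, both $N'$ and $\Phi'$ are $O(1/\lambda)$, so this function is $b^2\lambda+c''b\sqrt\lambda+o(1)$. Thus $c''=0$, and the polynomial is $b^2\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By \eqref{rel2} there is a smooth positive function $U(\lambda)$ such that
\[
b\sqrt\lambda-N'=b\sqrt\lambda\cosh U,\qquad-\Phi'=b\sqrt\lambda\sinh U.
\]
Differentiating \eqref{rel1} gives $N'-2\lambda N''=6a\Phi\Phi'$. Substitute the two formulas and cancel $2b\sqrt\lambda\sinh U$. We obtain
\begin{equation}\label{U}
\lambda U'=-3a\Phi,\qquad\text{and hence}\qquad(\lambda U')'=3ab\sqrt\lambda\sinh U.
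\end{equation}
Put $x=(c_0\lambda)^{3/4}$ with $c_0^{3/2}=16ab/3$. The second equation in \eqref{U} becomes the differential equation in \eqref{P3}.

Since $0<-\Phi'(0)<\infty$, we have $U=-\frac12\log\lambda+O(1)=-\frac23\log x+O(1)$ as $\lambda\to0$. Also $U\to0$ as $\lambda\to\infty$. So $U$ solves \eqref{P3} as a function of $x$. The solution is unique: the modulus of the difference of two solutions is a bounded radial subharmonic function on $\C^*$ that vanishes at infinity. Thus $U(\lambda)=u(x)$.

Letting $\lambda\to0$ in the first equation of \eqref{U} gives $3a\Phi(0)=\frac12$. Therefore
\[
\E\,e^{-\lambda L}=\Phi(\lambda)/\Phi(0)=-2\lambda U'(\lambda)=-\tfrac32xu'(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
At $\lambda=0$, relation \eqref{rel1} gives $N(0)=a\Phi(0)^2$. In the variable $x$ it therefore reads
\[
\frac d{dx}\,\frac N{x^2N(0)}=-\frac{9\,u'(x)^2}{2x}.
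\]
By \eqref{P3}, the function $\frac94(u'^2-2\cosh u+2)$ has the same derivative. Both functions vanish at infinity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
The connection formulas of McCoy, Tracy and Wu \cite{MTW} give, for the solution of \eqref{P3},
\[
e^{-u(x)}\sim\tfrac14g^2x^{2/3}\quad(x\to0),\qquad u(x)\sim\tfrac2\pi K_0(x)\quad(x\to\infty),
\]
where $K_0$ now denotes the modified Bessel function. Put $F(\lambda)=\E\,e^{-\lambda L/c_0}$. By \eqref{P3} and Theorem~\ref{T1}, $-F'=\frac98\sqrt\lambda\sinh u(\lambda^{3/4})$. Define $v$ by $e^{u(\lambda^{3/4})}=4g^{-2}\lambda^{-1/2}e^{v(\lambda)}$. Then $v(0)=0$, and
\[
2\lambda v'=1-F,\qquad-F'=\frac9{4g^2}\,e^v-\frac{9g^2}{64}\,\lambda e^{-v}.
\]
Hence the first moment of $L/c_0$ is $m_1=9/(4g^2)$, and $v=m_1\lambda/2+o(\lambda)$. The second moment is $9g^2/64-m_1^2/2$, which gives the stated ratio. Finally, $\log F(\lambda)\sim-\lambda^{3/4}$ as $\lambda\to\infty$. By de Bruijn's Tauberian theorem \cite[Theorem 4.12.9]{BGT}, $\log\P(L\le c_0\ell)\sim-\frac{27}{256}\ell^{-3}$ as $\ell\to0$. Replacing $\ell$ by $m_1\ell$ gives the last claim.
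\end{proof}

\end{document}
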